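\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\eps}{\varepsilon}
\newcommand{\I}{\mathcal I}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newenvironment{proof}[1][Proof]{\par\medskip\noindent{\em #1:} }{\hfill$\Box$\par\medskip}

\title{Heat invariants of high order and compactness of isospectral potentials in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on every closed Riemannian four-manifold the smooth potentials with a given Schr\"odinger spectrum form a compact set. The proof rests on a Cauchy--Hadamard formula for heat invariants in $\R^n$, $n\ge3$: their growth gives exactly the width of the tube in which the potential is holomorphic, and this growth is attained with a definite sign.
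\end{abstract}

\section{Introduction and main results}

This paper is concerned with the information about a real potential $V$ that is carried by the heat invariants of $H=-\Delta+V$. On a closed Riemannian manifold $(M,g)$ of dimension $n$, these are the coefficients in
$$
{\rm Tr}\,e^{-tH}\sim(4\pi t)^{-n/2}\sum_{j\ge0}a_jt^j,\qquad a_j=\int a_j(x)\,dx .
$$
In $\R^n$ the same integrals occur in the expansions of regularized traces and of the scattering phase, and Hitrik and Polterovich~\cite{HP} found closed formulas for all of them. The formulas involve large cancellations, and do not reveal the sign or the size of $a_j$.

A classical use of heat invariants is to show that isospectral sets are compact. Br\"uning~\cite{Br} proved this for potentials when $n\le3$. Donnelly~\cite{Do} treated higher dimensions under an a priori bound in $H^s$, $s>n/2-2$, and nonnegative potentials for $n\le9$; see also~\cite{AP,DH}. For general potentials these arguments stop at $n=4$. There $a_2$ controls the $L^2$ norm, which is invariant under $V\mapsto\lambda^2V(\lambda x)$. A sequence of potentials could therefore concentrate at a point, provided that the limiting profile has $(-1)^ja_j\le0$ for all $j\ge3$. We show that no such profile exists.

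\begin{theo}\label{compact}
Let $(M,g)$ be a closed Riemannian manifold of dimension four. The real potentials $V\in C^\infty(M)$ for which $-\Delta+V$ has a given spectrum form a compact subset of $C^\infty(M)$. More generally, for any constants $C_j$, the set of real $V$ with $(-1)^ja_j\le C_j$ for all $j\ge2$ is compact.
\end{theo}

Let now $V\in H^\infty(\R^n)=\bigcap_kH^k(\R^n)$. For $j\ge2$ the part of $a_j(x)$ linear in $V$ is a multiple of $\Delta^{j-1}V$. We define $a_j$ as the integral of the remaining terms, and put
$$
b_j=(-1)^ja_j,\qquad b_j^+=\max(b_j,0).
$$
Let $\rho\in[0,\infty]$ be the supremum of all $r\ge0$ such that $e^{r|\xi|}\hat V\in L^2$. Thus $|\Im z|<\rho$ is the largest round tube in which $V$ is holomorphic with $L^2$ bounds.

\begin{theo}\label{CH}
Let $n\ge3$ and let $V\in H^\infty(\R^n)$ be real and not identically zero. Then $b_j>0$ for infinitely many $j$, and
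\begin{equation}\label{radius}
\limsup_{j\to\infty}\Big(\frac{|b_j|}{j!}\Big)^{1/j}
=\limsup_{j\to\infty}\Big(\frac{b_j^+}{j!}\Big)^{1/j}=\frac1{4\rho^2}.
\end{equation}
\end{theo}

\noindent{\em Remark.} In particular, the expansion of the regularized trace never terminates, and it diverges unless $V$ is entire. Formula (\ref{radius}) is false for $n=1$: the potential $-2\cosh^{-2}x$ has $\rho=\pi/2$, while ${\rm Tr}(e^{-tH}-e^{t\Delta})=e^t\,{\rm erf}\sqrt t$. We do not settle (\ref{radius}) for $n=2$, or compactness for $n\ge5$.

\medskip\noindent{\em Example.} Let $V=-8(1+|x|^2)^{-2}$ in $\R^4$. Then $H\ge0$, since $H(1+|x|^2)^{-1}=0$. Nevertheless, both
$$
b_3=\frac16\int\Big(V^3+\frac12|\nabla V|^2\Big),\qquad
b_4=\frac1{24}\int\Big(V^4+2V|\nabla V|^2+\frac15(\Delta V)^2\Big)
$$
are negative. Here $\rho=1$, so that $b_j=j!\,(4+o(1))^{-j}$ along a subsequence.

\medskip
That late terms of semiclassical expansions are governed by closed orbits, possibly complex, is a principle going back to Balian and Bloch~\cite{BB}; see also~\cite{BH}. Here the orbit bounces between a complex singularity of $V$ and its conjugate. We first write its contribution as the squared norm of a reflected wave, in analogy with the one-dimensional trace formulas of~\cite{ZF}. We then show that for a decaying potential in dimension $n\ge3$ this wave cannot vanish. The second step was suggested by the theorem of Berest and Veselov~\cite{BV} that the poles of certain integrable potentials lie on hyperplanes, but we make no assumption on the nature of the singularities. For the relation between heat trace expansions and finite smoothness of $V$, see Smith and Zworski~\cite{SZ}.

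Section 2 continues the heat coefficients into the complex domain, and Section 3 treats the cases $\rho=0$ and $\rho=\infty$. The two steps just described occupy Sections 4 and 5. Theorem~\ref{compact} is deduced in Section 6. The proof of a lemma used in Section 4 is postponed to Section 7.

\section{Heat coefficients in the complex domain}

With Section 6 in mind, we prove Theorem~\ref{CH} for $V\in H^\infty(X)$, where $X$ is a disjoint union of at most countably many copies of $\R^n$. Norms and traces include a sum over the copies, and $\|\cdot\|$ is the $L^2$ norm. On each copy we write $V(x)=\int e^{ix\cdot\xi}\hat V(\xi)\,d\xi$. The letters $c,C$ denote positive constants that may change from line to line.

For $\Xi=(\xi_1,\dots,\xi_m)$ put $\hat V(\Xi)=\prod\hat V(\xi_i)$ and $\ell=\sum|\xi_i|$. Given $s\in[0,1]^m$, let $\bar p$ and $\sigma^2$ be the mean and the variance of the step function
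$$
p(u)=-\frac12\sum_i\xi_i+\sum_{s_i<u}\xi_i,\qquad 0\le u\le1 .
$$
Then
\begin{equation}\label{sig}
\bar p=\sum(\tfrac12-s_i)\xi_i,\qquad \sigma\le\sum\sqrt{s_i(1-s_i)}\,|\xi_i| .
\end{equation}
We call $\Xi$ {\em closed} if $\sum\xi_i=0$. By the triangle inequality, a closed curve of length $\ell$ lies in the ball of radius $\ell/4$ about the midpoint of any two points which bisect it. Hence
\begin{equation}\label{quarter}
\sigma\le\ell/4\quad\text{if $\Xi$ is closed.}
\end{equation}

Define the symmetric functions $w_j$ by
$$
e^{-tH}(x,x')\sim(4\pi t)^{-n/2}e^{-|x-x'|^2/4t}\sum_{j\ge0}(-t)^jw_j(x,x').
$$
They satisfy $w_0=1$ and $(j+(x-x')\cdot\partial_x)w_j=(V(x)-\Delta_x)w_{j-1}$. Expanding the exponential in the Feynman--Kac formula~\cite{Si} gives, for $j\ge1$,
\begin{equation}\label{wj}
w_j(z,z')=\sum_{m=1}^j\frac1{m!}\iint\frac{\sigma^{2(j-m)}}{(j-m)!}\,
e^{i\sum\xi_i\cdot(s_iz+(1-s_i)z')}\,\hat V(\Xi)\,ds\,d\Xi .
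\end{equation}
In particular, $w_1(z,z')$ is the mean of $V$ over the segment $[z',z]$. If
$$
\I(F)=(2\pi)^n\sum_{m\ge2}\frac1{m!}\int_{\Xi\ {\rm closed}}F(\Xi)\hat V(\Xi)\,d\xi_1\cdots d\xi_{m-1},
$$
then, with the terms $m>j$ omitted,
\begin{equation}\label{bj}
b_j=\I\Big(\int_{[0,1]^m}\frac{\sigma^{2(j-m)}}{(j-m)!}\,ds\Big).
\end{equation}
By Young's inequality, $\I(F)$ converges absolutely when $|F|\le C^me^{r\ell}$ with $r<\rho$. Thus (\ref{quarter}) shows that $\sum|b_j|(\tau/2)^{2j}/j!<\infty$ for $0<\tau<4\rho$, that is,
\begin{equation}\label{upper}
\limsup(|b_j|/j!)^{1/j}\le1/(4\rho^2).
\end{equation}

When $\rho>0$ we shall work with Hadamard's series
$$
v(\mu,z,z')=\sum_{j\ge1}w_j(z,z')\frac{(\mu^2/4)^{j-1}}{(j-1)!}.
$$
The function $x\mapsto v(\mu,x+z,x+z')$ on $X$ is denoted by $v[\mu,z,z']$, and similarly for $w_j$. Put
$$
h(\mu,z,z')=\max_{0\le s\le1}\Big(\sqrt{s(1-s)}\,|\Re\mu|+|s\Im z+(1-s)\Im z'|\Big).
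$$

\begin{lemma}\label{dom}
The function $v[\mu,z,z']$ continues holomorphically, with values in $L^2$, to the convex domain $\Omega=\{h<\rho\}$. If $a\ge0$ and $h+a\le r<\rho$, then
$$
\|e^{a|D|}v[\mu,z,z']\|\le CBe^{C|\mu|^2B},\qquad B=\|\langle\xi\rangle^ne^{r|\xi|}\hat V\|.
$$
As a function of $(\tau,z,z')$, where $\mu^2=\tau^2+(z-z')^2$, it satisfies
\begin{equation}\label{pde}
\Big(\partial_\tau^2+\frac{3-n}\tau\partial_\tau+\Delta_z\Big)v=V(z)v,
\end{equation}
and the same equation in $z'$.
\end{lemma}

\begin{proof}
Insert (\ref{wj}) and sum over $j$ first. By Poisson's integral for Bessel functions,
$$
\Big|\sum_{l\ge0}\frac{\sigma^{2l}(\mu^2/4)^{l+m-1}}{l!\,(l+m-1)!}\Big|\le|\mu|^{2m-2}e^{\sigma|\Re\mu|}.
$$
The estimate now follows from (\ref{sig}) and Young's inequality. Equation (\ref{pde}) is a restatement of the transport equations.
\end{proof}

\section{Non-analytic and entire potentials}

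\begin{prop}\label{an}
If $b_j\le K^jj!$ for some $K$ and all $j\ge2$, then $\rho>0$.
\end{prop}

\begin{proof}
Let $k\ge1$ and $j=k+n+2$. The term $m=2$ in (\ref{bj}) equals
$$
\frac{(2\pi)^n(k+n)!}{2(2k+2n+1)!}\int|\xi|^{2k+2n}|\hat V|^2\,d\xi .
$$
Given $0\le a\le1$, multiply the hypothesis by the factor which turns this term into $\int|\xi|^{2n}(ea|\xi|/k)^{2k}|\hat V|^2d\xi$. The right side becomes at most $(Ca)^{2k}$. By (\ref{quarter}) and Stirling's formula, the term $m=l+2$, $1\le l\le k+n$, is then bounded by the integral of $|\hat V(\Xi)|$ against
$$
\frac{C^m}{m!}\,\frac{k^{l+1}a^{2k}\ell^{2(k+n-l)}}{(2k)!}.
$$
We sum these weights over $1\le k\le J$. For $k\ge l$ we have $(2k)!\ge(2k/e)^{2l}(2k-2l)!$, and at most $n$ terms have $k<l$. With $N=\min(a\ell,2J)$, the sum is therefore at most
$$
\frac{C^m}{m!}a^2\langle\ell\rangle^{2n}\sum_{r\le2J}\frac{(a\ell)^r}{r!}
\le\frac{C^m}{m!}a^2\langle\ell\rangle^{2n}\Big(\frac{ea\ell}N\Big)^N .
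$$

Let $\phi(x)=\max_{0\le\theta\le J}(ex/\theta)^\theta$. Since $\Xi$ is closed, $\theta_i=N|\xi_i|/\ell\le J$, and so $(ea\ell/N)^N\le\prod\phi(a|\xi_i|)$. Also, the two largest $|\xi_i|$ are at least $\ell/2m$. Finally,
$\phi(x)^2\le C+C\sum_{k=1}^J(ex/k)^{2k}$.
By Young's inequality, $Y(a)=\|\langle\xi\rangle^n\phi(a|\xi|)\hat V\|$ satisfies
$$
Y(a)^2\le C+Ca^2e^{CY(a)},\qquad0\le a\le c,
$$
with constants independent of $J$. As $Y$ is continuous, it is bounded independently of $J$ on a fixed interval $[0,a_0]$. When $J\to\infty$, $\phi(x)$ increases to $e^x$, and hence $\rho\ge a_0$.
\end{proof}

For entire potentials we use an exact identity.

\begin{lemma}\label{square}
If $0<\tau<2\rho$ and $\mu^2=\tau^2-|\eta|^2$, then
\begin{equation}\label{sq}
\int_{|\eta|<\tau}\big\|v[\mu,\tfrac i2\eta,-\tfrac i2\eta]\big\|^2d\eta
=(4\pi)^{n/2}\sum_{j\ge2}\binom{2j-2}{j-1}\frac{b_j\,(\tau^2/4)^{j-2+n/2}}{\Gamma(j-1+n/2)}.
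\end{equation}
\end{lemma}

\begin{proof}
Divide the interval $[0,1]$ in (\ref{bj}) in the ratio $t_1:t_2$, and put $\lambda_i=1/t_i$, $\lambda=\lambda_1+\lambda_2$. The means and variances of $p$ on the two parts satisfy
$$
(t_1+t_2)\sigma^2=t_1\sigma_1^2+t_2\sigma_2^2+\lambda^{-1}|\bar p_1-\bar p_2|^2 .
$$
Write the exponential of the last term as a Gaussian integral of $e^{\eta\cdot(\bar p_1-\bar p_2)}$. By (\ref{wj}) we obtain the identity of formal series
$$
\sum_{j\ge2}b_j\frac{\lambda^j}{\lambda_1^j\lambda_2^j}
=\Big(\frac\lambda{4\pi}\Big)^{n/2}\sum_{k,l}\frac1{\lambda_1^k\lambda_2^l}\iint e^{-\lambda|\eta|^2/4}\,w_k\overline{w_l}\,dx\,d\eta .
$$
Here $w_k=w_k(x+i\eta/2,x-i\eta/2)$ is expanded in powers of $\eta$, and terms of degree at most one in $V$ are omitted, so that $k+l\ge2$.

In each homogeneous component set $\lambda_2=\lambda-\lambda_1$ and take the residue at $\lambda_1=0$. The terms with $kl=0$ disappear, while $\lambda_1^{-k}\lambda_2^{-l}$ becomes $\binom{k+l-2}{k-1}\lambda^{1-k-l}$. The resulting identity is the termwise Laplace transform of (\ref{sq}) in the variable $\tau^2/4$. Both sides of (\ref{sq}) are $\tau^n$ times analytic functions, so the lemma follows.
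\end{proof}

\begin{prop}\label{entire}
If $V\ne0$ and $\rho=\infty$, then $b_j>0$ for infinitely many $j$.
\end{prop}

\begin{proof}
Otherwise (\ref{sq}) is bounded by a power of $\tau$ for large $\tau$. Let $A(r)=\|e^{r|\xi|}\hat V\|\ge ce^{cr}$. There are arbitrarily large $r$ such that
$$
A(r+3\eps)\le A^{1.1},\qquad\text{where } A=A(r),\quad\eps=1/\log A,
$$
since otherwise iteration would make $A$ infinite at a finite point. Take $\tau=2r+2\eps$ and consider the shell of those $\eta$ for which $0\le\mu^2\le A^{-1.3}$.

Apply Lemma~\ref{dom} with $r+2\eps$ in place of $r$, so that $A\le B\le A^{1.1+o(1)}$. Schwarz's lemma on the disc $|\mu|^2\le1/B$ gives
$$
\|v-w_1\|\le C\mu^2B^2\le A^{0.9+o(1)}
$$
on the shell. On the other hand, the Fourier transform of $w_1[i\eta/2,-i\eta/2]$ is $\hat V(\xi)\sinh(\xi\cdot\eta/2)/(\xi\cdot\eta/2)$. On a sphere $|\eta|={\rm const}$ in the shell, the mean square of this multiplier is at least $c(\eps/r)^{n+2}e^{2r|\xi|}$. Since $r\le C\log A$, the spherical mean of $\|v\|^2$ is at least $A^{2-o(1)}$. Hence (\ref{sq}) is at least $A^{0.7-o(1)}\ge e^{c\tau}$, a contradiction.
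\end{proof}

\section{A trace formula at imaginary time}

It remains to treat $0<\rho<\infty$, and by scaling we may take $\rho=1$. In view of (\ref{upper}), we have to refute the inequality
\begin{equation}\label{hyp}
\limsup(b_j^+/j!)^{1/j}<1/4,
\end{equation}
which is assumed in this section and the next.

We shall use the following consequence of Cauchy's inequalities and the two constants theorem. If $f$ is holomorphic, with values in a Hilbert space, in a polydisc $P\subset\mathbf C^d$ of radius $r$ with real centre, then
\begin{equation}\label{small}
\sup_{P/2}\|f\|\le C_r\|f\|_{L^2(P\cap\R^d)}^\theta\,\sup_P\|f\|^{1-\theta},
\end{equation}
where $P/2$ is the concentric polydisc of radius $r/2$, and $\theta>0$ depends only on $d$.

For $\tau>|\eta|$ and $\mu^2=\tau^2-\eta^2$, introduce the Riesz kernels
$$
R_j(\tau,\eta)=\frac{(4\pi)^{(1-n)/2}\,(\mu^2/4)^{j+(1-n)/2}}{2\,\Gamma(j+(3-n)/2)} .
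$$
The wave kernel at imaginary time and its regularized trace are
$$
S(\tau,\eta)=\sum_{j\ge1}w_j[\tfrac i2\eta,-\tfrac i2\eta]\,R_j(\tau,\eta),\qquad U(\tau)=\sum_{j\ge2}b_jR_j(\tau,0).
$$
By (\ref{wj}), the Fourier transform of $S$ in $x$ is $\hat S(\tau,\eta,\xi)=\sum_m\frac1{m!}\int_{\sum\xi_i=\xi}S_\Xi\,\hat V(\Xi)$, and $U(\tau)=\I(S_\Xi(\tau,0))$, where
\begin{equation}\label{SX}
S_\Xi(\tau,\eta)=\int_{[0,1]^m}e^{\eta\cdot\bar p}\sum_{l\ge0}\frac{\sigma^{2l}}{l!}R_{m+l}(\tau,\eta)\,ds .
\end{equation}
For complex $\tau,\eta$ with $c\le|\mu|\le C$, the integrand is bounded by
\begin{equation}\label{Sbd}
C^m\langle\ell\rangle^ne^{|\mu|\sigma+|\eta||\bar p|}\le C^m\langle\ell\rangle^n\exp\Big(\frac\ell2\sqrt{|\mu|^2+|\eta|^2}\Big).
\end{equation}
Thus $S$ is analytic for $\tau<2$, and $U$ for $\tau<4$.

Fix a smooth radial function $\psi(\eta)$ which equals $1$ for $|\eta|\le1/2$, equals $0$ for $|\eta|\ge3/2$, and has negative radial derivative in between. For a proper nonempty subset $I\subset\{1,\dots,m\}$, let $\xi_I=\sum_{i\in I}\xi_i$, and let $S_I$ be the function (\ref{SX}) of the corresponding subtuple.

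\begin{lemma}\label{flux}
For closed $\Xi$ put
$$
\begin{aligned}
D_\Xi={}&(\tau_1+\tau_2)(\partial_{\tau_1}+\partial_{\tau_2})\sum_I\int|\xi_I\cdot\nabla\psi|\,S_I(\tau_1,\eta)S_{I^c}(\tau_2,-\eta)\,d\eta\\
&-4(\partial_\tau S_\Xi)(\tau_1+\tau_2,0).
\end{aligned}
$$
There are $c,C>0$, independent of $\Xi$, such that $|D_\Xi|\le C^me^{(1-c)\ell}$ for all complex $\tau_1,\tau_2$ with $|\tau_i-2|\le c$.
\end{lemma}

Each of the two terms may be as large as $e^{\ell}$, up to a power of $\ell$. The lemma is proved in Section 7. Let $\mathcal H$ be the $L^2$ space of the measure $(2\pi)^n|\xi\cdot\nabla\psi(\eta)|\,d\xi\,d\eta$.

\begin{prop}\label{norefl}
The function $\tau\mapsto\hat S(\tau)\in\mathcal H$ continues holomorphically to a neighbourhood of $\tau=2$.
\end{prop}

\begin{proof}
For $3/2<\tau_1,\tau_2<2$ let $Q(\tau_1,\tau_2)=(\hat S(\tau_1),\hat S(\tau_2))_{\mathcal H}$ and $\tau=\tau_1+\tau_2$. Since $V$ is real, $\hat S(\tau_2,-\eta,-\xi)=\overline{\hat S(\tau_2,\eta,\xi)}$. This gives the trace formula
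$$
\tau(\partial_{\tau_1}+\partial_{\tau_2})Q-4U'(\tau)=\I(D_\Xi),
$$
whose right side is holomorphic near $(2,2)$ by Lemma~\ref{flux}.

By (\ref{hyp}), $2U'(\tau)/\tau$ has a primitive $U_1-U_2$, where $U_1$ is holomorphic near $\tau=4$, and $U_2$ is a power series with nonnegative coefficients converging for $|\tau|<4$. Let $G=Q+U_2(\tau_1+\tau_2)$. Then $(\partial_{\tau_1}+\partial_{\tau_2})G$ continues holomorphically to a neighbourhood of $(2,2)$. Integrating in the direction $(1,1)$, we see that $G$ does so too. Therefore, for all real $t<2$ close to $2$,
$$
\|\partial_t^k\hat S(t)\|_{\mathcal H}^2\le\partial_{\tau_1}^k\partial_{\tau_2}^kG(t,t)\le C^{k+1}k!^2,
$$
which proves the claim.
\end{proof}

Fix a unit vector $\omega$, and use coordinates $z=(z_\perp,z_n)$ in which $\omega=e_n$. We now carry this information towards the boundary of the tube.

\begin{prop}\label{gain}
There is $c>0$ such that, for all small $\lambda>0$, $v[\mu,z,z']$ continues holomorphically to the polydisc with centre
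$$
\big(\sqrt3\,\lambda,\ i(1-\tfrac12\lambda)\omega,\ i(1-\tfrac32\lambda)\omega\big)\in\partial\Omega
$$
and with radii $c\lambda$ in $\mu,z_n,z_n'$ and $c\sqrt\lambda$ in the other variables.
\end{prop}

\begin{proof}
For $\Lambda=1,2,\dots$ let $P_\Lambda$ be the projection onto the frequencies with $\Lambda\le-\xi_n<\Lambda+1$ and $-\xi_n\ge|\xi|/2$. For such $\xi$ the weight of $\mathcal H$ is bounded below on the ball $\mathcal B=\{|\eta-\omega|\le1/4\}$. By Proposition~\ref{norefl}, $P_\Lambda S(\tau,\cdot)$ is bounded in $L^2(\mathcal B\times X)$ on a disc about $\tau=2$, uniformly in $\Lambda$. By (\ref{Sbd}) it is $O(e^{-c\Lambda})$ on an interval to the left of $2$. By the two constants theorem it is $O(e^{-c\Lambda})$ near $2$ as well.

Apart from a constant factor and finitely many initial terms, $v$ is the Riemann--Liouville integral of $S$ of order $(n-3)/2\ge0$ in the variable $\mu^2/4$. The projections of the initial terms decay exponentially in $\Lambda$. The same is true of the rest of the series for $|\eta|\le\tau\le2-c$. Hence there is $c_1>0$ such that
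$$
\big\|P_\Lambda v[\mu,\tfrac i2\eta,-\tfrac i2\eta]\big\|_{L^2(\mathcal B\times X)}\le Ce^{-c_1\Lambda},\qquad3/2\le\tau<2 .
$$
Apply (\ref{small}) in the variables $(\tau,\eta)$, on a polydisc of radius $c\eps$ about $(1-\eps)(2,\omega)$. On this polydisc $v$ is bounded by Lemma~\ref{dom}. As $\theta$ does not depend on $\eps$, we may fix a small $\eps\le\theta c_1/4$. A common translation of $z,z'$ by $b$ costs only a factor $e^{C|b|\Lambda}$, and so
\begin{equation}\label{start}
\|P_\Lambda v\|\le Ce^{-2\eps\Lambda}\quad\text{in a neighbourhood of }(1-\eps)(\sqrt3,\tfrac i2\omega,-\tfrac i2\omega).
\end{equation}

Let $\gamma>0$ be small, let $|\mu'|,|b_n|,|b_n'|\le\gamma$ and $|b_\perp|,|b_\perp'|\le\sqrt\gamma$, and put
$$
F(\lambda)=v[\sqrt3\lambda+\mu',\ \tfrac i2\lambda\omega+b,\ -\tfrac i2\lambda\omega+b'],\qquad0\le\Re\lambda\le1-\eps,\quad|\Im\lambda|\le1 .
$$
We claim that the argument stays in $\Omega$ when $z,z'$ are translated by $ia\omega$, where $a=1-\Re\lambda-C_1\gamma$ and $C_1$ is a large constant. Indeed, $\sqrt{3s(1-s)}+|s-\frac12|\le1$. Where $|a+(s-\frac12)\Re\lambda|\ge1/10$, the offsets change the expression defining $h$ by $O(\gamma)$. For the other $s$ that expression is at most $\sqrt3/2+1/10+O(\sqrt\gamma)<1$.

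It follows that the subharmonic function
$$
\log\|P_\Lambda F(\lambda)\|+(1-\Re\lambda-C_1\gamma)\Lambda
$$
is at most $C_\gamma$ on the rectangle. By (\ref{start}) it is at most $C_\gamma-\eps\Lambda$ on a fixed segment of the right side. Seen from a small real $\lambda$, this segment has harmonic measure at least $c\lambda$. Taking $\gamma$ to be a small multiple of $\lambda$, we get
$$
\|P_\Lambda F(\lambda)\|\le C_\lambda e^{-(1-\lambda+c\lambda)\Lambda}.
$$
The remaining frequencies satisfy $-\xi_n\le1+|\xi|/2$, and $e^{|D|/2}F(\lambda)\in L^2$ by Lemma~\ref{dom}. We can therefore translate $F(\lambda)$ by $i(1-\lambda)\omega$, holomorphically in $\mu',b,b'$. This is the required continuation.
\end{proof}

\section{Analytic continuation of the potential}

At distance $d$ from the boundary of the tube, Lemma~\ref{dom} gives analyticity of $v$ for times $|\tau|<2d$. Using (\ref{pde}), we replace the factor $2$ by an arbitrarily large one.

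\begin{prop}\label{long}
There exist $0<d<\delta<1$, with $\delta/d$ as large as we please, such that $v[\mu,z,z']$, as a function of $(\tau,z,z')$, is holomorphic in a neighbourhood of the set
$$
|\tau|\le\delta,\qquad|\Re z|,|\Re z'|\le\delta,\qquad\Im z=\Im z'=(1-d)\omega .
$$
\end{prop}

\begin{proof}
Put $\zeta=z_\perp-z_\perp'$ and $T^2=\tau^2+\zeta^2=\mu^2-(z_n-z_n')^2$. When $z,z'$ are at the centre of the polydisc in Proposition~\ref{gain}, we have
$$
\mu^2=T^2-\lambda^2,\qquad h=1-\lambda+\tfrac12\sqrt{(\Re\mu)^2+\lambda^2}.
$$
So $h<1$ on the disc $|T|\le2\lambda$, except at $T=\pm2\lambda$, and these points are covered by Proposition~\ref{gain}. Hence, for some $c_0>0$ and all small $\lambda$, $v$ is holomorphic for $|T|\le(2+c_0)\lambda$, for $z_n,z_n'$ near their central values, and for $|z_\perp|,|z_\perp'|\le c_0\sqrt\lambda$.

For fixed $z'$, equation (\ref{pde}) reads
$$
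-\partial_{z_n}^2v=\Big(\partial_T^2+\frac{2+2\zeta\cdot\partial_\zeta}T\,\partial_T+\Delta_\zeta-V\Big)v .
$$
Let $v_{kj\alpha}\in L^2$ be the coefficient of $(z_n-i(1-\lambda/2))^kT^{2j}\zeta^\alpha$ in $v$, and let
$$
M(s,r,L)=\sum_{k\le K}\sum_{j,\alpha}\|v_{kj\alpha}\|\,s^kr^{2j}L^{|\alpha|}.
$$
Fix a large $A$ and a small $\gamma>0$, and put $d=\gamma\lambda$, $r_0=c_0\lambda$. If $\lambda$ is small enough and $|z'_\perp|\le nA\lambda$, the polydisc with radii $s=(\lambda-d)/2$ in $z_n$ and $L=A\lambda$ in $\zeta$ lies strictly inside the tube. There the Taylor series of $V$ converges absolutely in $L^\infty$. For $r,L\ge r_0$ the equation gives
$$
\partial_s^2M\le\Big(\partial_r^2+\frac{2+2L\partial_L}r\partial_r+\partial_L^2+C_\lambda\Big)M\le Y^2M,\qquad Y=\partial_r+\frac{L\partial_L}{r_0}+\kappa,
$$
with a large constant $\kappa$ independent of $K$. Thus $e^{-\kappa s}(\partial_s+Y)M$ does not increase along the curve
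$$
r=(2+c_0)\lambda-s,\qquad L=A\lambda e^{-s/r_0}.
$$
Its initial value is independent of $K\ge1$. So we may move $z_n$ by $s$, at the cost of $s$ in the radius for $T$ and of a factor $e^{-s/r_0}$ in the radius for $\zeta$. The bounds are locally uniform in $z'$.

Next fix $z$ and do the same for $z_n'$, with $s=(3\lambda-d)/2$. If $A$ is large in terms of $c_0$, we find that $v$ is holomorphic for
$$
|T|<c_0\lambda,\quad|z_\perp|,|z_\perp'|<\lambda,\quad|z_n-i(1-\tfrac\lambda2)|<\tfrac{\lambda-d}2,\quad|z_n'-i(1-\tfrac{3\lambda}2)|<\tfrac{3\lambda-d}2 .
$$
The points of this set with $T=0$, $z_\perp=z_\perp'=0$ and imaginary $z_n,z_n'$ belong to $\Omega$, so the continuation agrees with the original $v$ near them. For small $\gamma$ the set contains the one in the statement, with $\delta=\sqrt{\lambda d}/4=d/(4\sqrt\gamma)$.
\end{proof}

At a fixed height $y$, the function $f(\tau,x,x')=v(\mu,x+iy,x'+iy)$ satisfies
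\begin{equation}\label{ell}
\Big(2\partial_\tau^2+\frac{2(3-n)}\tau\partial_\tau+\Delta_x+\Delta_{x'}\Big)f=(q(x)+q(x'))f,
\end{equation}
where $q(x)=V(x+iy)=f(0,x,x)$. We apply to this equation the method of nested domains~\cite{MN}. Let $\mathcal Q$ be the product of a complex disc in $\tau$, centred at $0$, and of two balls in $\R^n$. Let $\mathcal Q_r$ be obtained by decreasing the three radii by $r$.

\begin{lemma}\label{reg}
Let $f$ be a bounded smooth solution of (\ref{ell}) in $\mathcal Q$, even and holomorphic in $\tau$, and let $0<r_0\le1$ be smaller than the radii of $\mathcal Q$. Assume that either

{\rm(a)} $q$ has a bounded holomorphic extension to the complex $r_0$-neighbourhood of the two balls, or

{\rm(b)} the balls coincide, $q(x)=f(0,x,x)$, and $|f|\le1$.

\noindent Then $f$ extends holomorphically in $(x,x')$ to distance $cr_0$ from $\mathcal Q_{r_0}$, where $c$ depends only on $n$. In case {\rm(b)} the extension is bounded by $2\sup_{\mathcal Q}|f|$.
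\end{lemma}

\begin{proof}
Let $N_k(f)$ be the supremum of $r^k|(e\cdot\partial_x+e'\cdot\partial_{x'})^kf|/k!$ over $\mathcal Q_r$, over $0<r\le r_0$, and over real $|e|,|e'|\le1$. Differentiate (\ref{ell}) $k$ times. Apply the interior gradient estimate for the Laplacian on balls of radius $r/(4k+4)$, and Cauchy's inequality in $\tau$ with the same radius. For even functions, $\tau^{-1}\partial_\tau$ is bounded by the supremum of $\partial_\tau^2$. We get
$$
N_{k+1}(f)\le CN_k(f)+\frac C{(k+1)^2}\sum_{l=0}^kN_l(q)N_{k-l}(f),\qquad C=C(n)\ge1 .
$$
In case (a) the $N_l(q)$ are bounded, so $N_{k+1}(f)\le2C\max_{l\le k}N_l(f)$ for large $k$. In case (b) we have $N_l(q)\le N_l(f)$, and induction gives $N_k(f)\le(2C)^kN_0(f)$. It remains to sum the Taylor series.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{CH}]
By (\ref{upper}) and Propositions~\ref{an} and~\ref{entire}, it suffices to derive a contradiction from $\rho=1$ and (\ref{hyp}). Let $\Sigma\subset X$ be the closed set of those $x$ for which $V$ does not continue from the tube to a neighbourhood of $x+i\omega$.

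{\em The set $\Sigma$ is compact.} Take $d,\delta$ from Proposition~\ref{long} and $y=(1-d)\omega$. Let $m(x_0)$ be the supremum of $|f|$ over $|\tau|,|x-x_0|,|x'-x_0|\le\delta$. By the mean value inequality for holomorphic functions, $m\in L^2(X)$ and $m\le1$ outside a compact set. At such points Lemma~\ref{reg}(b) extends $V$ to the ball of radius $c\delta$ about $x_0+iy$, with $|V|\le2m(x_0)$. We may assume that $c\delta\ge3d$, and then $x_0\notin\Sigma$.

{\em The set $\Sigma$ is empty.} Otherwise let $x_0$ be a point of $\Sigma$ of largest norm in its copy of $\R^n$. Since $n\ge3$, there is a unit vector $e$ orthogonal to $\omega$ and to $x_0$. Put $L=\delta/10$. The points $x_\pm=x_0\pm Le$ do not belong to $\Sigma$.

Lemma~\ref{reg}(a), with $r_0=d/2$, lets us replace the depth $d$ by $(1-c)d$ while decreasing the radii by at most $d$. We repeat this indefinitely. The total loss in the radii is at most $d/c$, which we may assume to be less than $\delta/2$. Thus $f$ is defined for $|\tau|,|x-x_0|,|x'-x_0|<\delta/2$ at heights $y$ arbitrarily close to $\omega$.

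Now $V$ is holomorphic in fixed balls about $x_\pm+i\omega$. One more application of Lemma~\ref{reg}(a), on small balls about $x_\pm$, extends $v$ to a neighbourhood of $(x_++i\omega,x_-+i\omega)$, for $|\tau|<\delta/3$. Setting $\mu=0$, we see that $w_1$ extends to such a neighbourhood. In other words, the X-ray transform
$$
F(z,\beta)=\int_{-L}^LV(z+se+s\beta\omega)\,ds
$$
continues holomorphically to a neighbourhood of $(x_0+i\omega,0)$.

We invert it locally, in the spirit of~\cite{BQ}. For $z$ in the tube and small $b>0$,
$$
\int_{-b}^b\partial_{z_n}F\,d\beta=\int_{-L}^L\big(V(z+se+sb\omega)-V(z+se-sb\omega)\big)\frac{ds}s .
$$
Let $\gamma_\pm$ be arcs from $-L$ to $L$ whose interiors lie in $0<\pm\Im s<b$. Deforming the contours, we obtain for $z$ near $x_0+i(1-\eps)\omega$, with $\eps>0$ small,
$$
2\pi iV(z)=\int_{\gamma_-}V(z+se+sb\omega)\frac{ds}s-\int_{\gamma_+}V(z+se-sb\omega)\frac{ds}s-\int_{-b}^b\partial_{z_n}F\,d\beta .
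$$
For $z=x_0+i\omega$ and $u=|\Im s|$, the imaginary parts of the arguments have squared length $(1-bu)^2+u^2<1$, except at the ends of the arcs. Near the ends $V$ is holomorphic. So the right side is holomorphic near $x_0+i\omega$, contrary to $x_0\in\Sigma$.

The two steps show that $V$ is holomorphic near $X+it\omega$, with bounded $L^2$ norms, for $0\le t\le1+\eps$ and some $\eps=\eps(\omega)>0$. By the Paley--Wiener theorem, $e^{-(1+\eps)\omega\cdot\xi}\hat V\in L^2$. Since $\omega$ was arbitrary and the sphere is compact, $\rho>1$. This is the desired contradiction.
\end{proof}

\section{Isospectral potentials in dimension four}

\begin{proof}[Proof of Theorem~\ref{compact}]
We recall the structure of the heat invariants~\cite{Gi,Br,Do}. First, $a_2=\frac12\|V-{\rm Scal}/6\|^2+C(g)$, so $\|V\|$ is bounded on our set. For $j\ge3$, integration by parts gives
\begin{equation}\label{str}
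(-1)^ja_j=c_j\|\nabla^{j-2}V\|^2+\int_MP_j+\int_MP_j',\qquad c_j>0 .
\end{equation}
Here $P_j$ and $P_j'$ are universal sums of complete contractions of weight $2j$, where $V$ and the curvature have weight two and $\nabla$ has weight one. Each term of $P_j$ has at least three factors $\nabla^{k_i}V$ and no curvature, while each term of $P_j'$ contains curvature. We may arrange that $k_i\le j-3$, that $\sum k_i\le2(j-3)$, and that $V$ is not differentiated in the terms linear in $V$.

For $m\ge2$ such factors, the Gagliardo--Nirenberg inequality gives
$$
\int\prod|\nabla^{k_i}V|\le C\|V\|_\infty^{m-2}\|V\|_{H^{j-3}}^2 .
$$
By induction, upper bounds on $\|V\|_\infty$, $\|V\|$ and all $(-1)^ja_j$ imply bounds on all Sobolev norms. This holds uniformly for the metrics $\lambda^2g$, $\lambda\ge1$. Indeed, they have uniformly bounded local geometry, and a curvature monomial of weight $k\ge2$ has $L^2$ norm $O(\lambda^{2-k})$ and $L^1$ norm $O(\lambda^{4-k})$. Both sets in the theorem are closed, so it suffices to bound $\|V\|_\infty$.

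Suppose that $\lambda_i^2=\|V_i\|_\infty\to\infty$, and consider $W_i=\lambda_i^{-2}V_i$ on $(M,\lambda_i^2g)$. Then $\|W_i\|_\infty=1$, the $L^2$ norm is unchanged, and $a_j$ is multiplied by $\lambda_i^{4-2j}$. Hence $W_i$ is bounded in every $H^k$ and $C^k$, and
\begin{equation}\label{neg}
\limsup_{i\to\infty}\,(-1)^ja_j(W_i)\le0,\qquad j\ge3 .
\end{equation}

We extract profiles by concentration compactness~\cite{Li}. Suppose that sequences $x_i^1,\dots,x_i^{\alpha-1}$ have been chosen. Let $h_\alpha$ be the supremum of $\limsup|W_i(x_i)|$ over all sequences $x_i$ whose distance from these tends to infinity. If $h_\alpha=0$ we stop. Otherwise, passing to a subsequence, choose such a sequence $x_i^\alpha$ with $|W_i(x_i^\alpha)|\ge h_\alpha/2$, so that $W_i$ converges in $C^\infty_{\rm loc}$, in normal coordinates at $x_i^\alpha$, to a function $W^\alpha$ on $\R^4$. Finally take a diagonal subsequence.

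By Fatou's lemma the $W^\alpha$ form a potential $W\in H^\infty(X)$, with
$$
\|\nabla^kW\|\le\liminf\|\nabla^kW_i\|,
$$
and $W\neq0$ because $h_1=1$. If there are infinitely many profiles, then $h_\alpha\to0$, since $\|W^\alpha\|^2\ge ch_\alpha^6$. Consequently $W_i$ is uniformly small outside sufficiently many large balls about the $x_i^\alpha$, and by interpolation so are its derivatives. Each term of $P_j$ has at least three factors, so $\int P_j(W_i)\to\int_XP_j(W)$. Also $\int P_j'(W_i)=O(\lambda_i^{-2})$.

Now (\ref{str}) and (\ref{neg}) give $b_j(W)\le0$ for all $j\ge3$. This contradicts Theorem~\ref{CH}, which we proved for potentials on $X$.
\end{proof}

\section{Proof of Lemma \ref{flux}}

The idea is the following. Up to exponentially smaller terms, the trace comes from loops of length $4$ which run back and forth along a diameter of the unit ball. As two opposite points travel around such a loop, their difference crosses the support of $\nabla\psi$ exactly four times. The first term of $D_\Xi$ counts these crossings.

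By (\ref{Sbd}) and (\ref{quarter}), $|D_\Xi|\le C_\eps^me^{(1+C\eps)\ell}$ for $|\tau_i-2|\le\eps$. In view of (\ref{small}), it suffices to treat real $\tau_1,\tau_2$. We put $\tau=\tau_1+\tau_2$, and by continuity we may assume that $\ell>0$.

\medskip\noindent{\em Step 1: convolutions.} Let $E(\tau,\eta)$ be the forward fundamental solution of the wave equation, and let $E_p=e^{p\cdot\eta}E$. The Fourier--Laplace transform of $E_p$ is $(\lambda^2+(q+ip)^2)^{-1}$. By Riesz's formula~\cite{Ri}, $j!$ times the $(j+1)$-fold convolution of $E$ equals $R_j$ inside the light cone.

Let $\bar p$ and $\sigma$ refer to the step function with successive values $p_0,\dots,p_m$ and jumps at $s_1<\dots<s_m$. Feynman's parametric formula gives, for large $\lambda$,
$$
\prod_{i=0}^m\frac1{\lambda^2+(q+ip_i)^2}=\int_{0<s_1<\dots<s_m<1}\frac{m!\,ds}{(\lambda^2+(q+i\bar p)^2-\sigma^2)^{m+1}} .
$$
Expand in $\sigma^2$ and compare with (\ref{SX}). Inside the cone, $S_\Xi$ is the sum, over all orderings of the jumps $\xi_i$, of the convolutions $k=E_{p_0}*\dots*E_{p_m}$, normalized by $p_0+p_m=0$. Adding $a$ to all $p_i$ multiplies $k$ by $e^{a\cdot\eta}$.

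\medskip\noindent{\em Step 2: the flux for fixed times.} Fix distinct times $s_1,\dots,s_m$ on the circle $\R/\tau\mathbf Z$. From now on $p(s)$ is the step function on this circle with jumps $\xi_i$ at $s_i$, normalized so that its $m$ values have sum zero. Consider the evolution
$$
\partial_s\Phi=\begin{pmatrix}0&1\\-(q+ip(s))^2&0\end{pmatrix}\Phi,\qquad
\Phi(s_i+0)=N\Phi(s_i-0),\qquad N=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
$$
Let $\Phi_1,\Phi_2$ be its propagators over the arcs $\Gamma_1=[s,s+\tau_1]$ and $\Gamma_2=[s+\tau_1,s+\tau]$. Let $\beta$ be a standard mollifier supported in the ball of radius $\kappa=e^{-\delta\ell}/10$, with $\delta>0$ to be chosen. Denote by $K_i$ the inverse Fourier transform of $\Phi_i$ in $q$, convolved with $\beta$. Below $K_1$ is evaluated at $\eta$ and $K_2$ at $-\eta$, and $\nabla$ is the gradient in $\eta$. Put
$$
A=\int\tr K_1K_2\,d\eta,\qquad f(s)=\int\psi\,\tr K_1K_2\,d\eta .
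$$
By cyclicity of the trace, $A$ is independent of $s$ and $f$ is continuous. Write $p=p(s)$ and $p'=p(s+\tau_1)$. Away from finitely many $s$, the evolution equation and Green's formula give $f'=-\int\nabla\psi\cdot J\,d\eta$, where
$$
\begin{aligned}
J={}&\tr N\big((\nabla K_1)K_2-K_1\nabla K_2-2p'K_1K_2\big)\\
&-\tr\big((\nabla K_1)NK_2-K_1N\nabla K_2-2pK_1NK_2\big).
\end{aligned}
$$
Define the unsigned flux by
$$
g(s)=-\int{\rm sgn}\big((p'-p)\cdot\nabla\psi\big)\,\nabla\psi\cdot J\,d\eta .
$$

\medskip\noindent{\em Step 3: counting the crossings.} We claim that for suitable $\delta$ and $c$, uniformly in the times $s_i$ and in $|\tau_i-2|\le c$,
\begin{equation}\label{count}
\int_0^\tau g(s)\,ds=4A+O(e^{(1-c)\ell}).
\end{equation}

We have $|\Im\sqrt{(q+ip)^2}|\le|p|$, and between two factors $N$ only the upper right entry of the free propagator enters. Shifting the contour $q\mapsto q-ia_i$ in $K_i$, with $|a_i|\le2\ell$, we find
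\begin{equation}\label{shift}
|\tr K_1K_2|+|J|\le C_\delta\kappa^{-2n-7}\exp\Big((a_1-a_2)\cdot\eta+\int_{\Gamma_1}|p-a_1|+\int_{\Gamma_2}|p-a_2|\Big).
\end{equation}
The left side vanishes for $|\eta|\ge3$. Whenever the exponent can be made at most $(1-c)\ell$, the contribution is negligible, provided that $\delta$ is small in terms of $c$. In particular, (\ref{count}) holds if $\int_0^\tau|p-a|\le(1-c)\ell$ for some $|a|\le\ell$.

Suppose that there is no such $a$. Given $\eps>0$, we assert that for $c$ small enough there are $a_0$ and a unit vector $\omega$ such that, after a rotation of the circle,
\begin{equation}\label{two}
|p-a_0-\tfrac\ell4\omega|\le\eps\ell\ \text{ on }[\eps,2-\eps],\qquad|p-a_0+\tfrac\ell4\omega|\le\eps\ell\ \text{ on }[2+\eps,4-\eps].
\end{equation}
To see this, take a sequence of configurations with $c\to0$. Normalize $\ell=1$, and translate $p$ so that $|p|\le1/4$. By Helly's theorem a subsequence converges pointwise to a function $p$ on $\R/4\mathbf Z$ of variation at most one, with $\int|p-a|\ge1$ for $|a|\le1/2$. Then $|p|=1/4$ almost everywhere. No other ball of radius $1/4$ contains the values of $p$, for they would then lie in a smaller ball.

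Apply the remark preceding (\ref{quarter}) to the closed curve traced by $p$, with the jumps filled in by segments. If $\omega/4$ is a value of $p$ with $|\omega|=1$, the point opposite to it on the curve must be $-\omega/4$. So the curve is a diameter described once in each direction, and $p=\pm\omega/4$ on two complementary arcs. The arcs have equal length, since $a=0$ minimizes $\int|p-a|$. The two jumps exhaust the variation, so the convergence is uniform away from them. This proves (\ref{two}).

For $0\le s\le\tau$ put $\eta(s)=2(|s-2|-1)\omega$. In (\ref{shift}) take $a_2=a_0$ and $a_1=a_0+\ell e$. Since $|\pm\omega/4-e|\le1/4\mp e\cdot\omega+2|e|^2$, the exponent is at most
$$
\ell\big(1+e\cdot(\eta-\eta(s))+4|e|^2+C\eps\big).
$$
Choose $e$ of length $1/80$, opposite to $\eta-\eta(s)$, and fix $\eps$ small. Then the region $|\eta-\eta(s)|\ge1/10$ is negligible in $A$, $f$, $f'$ and $g$. Up to negligible errors,
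$$
f(0)=f(2)=f(\tau)=0,\qquad f(1)=f(3)=A .
$$
If $|\eta-\eta(s)|<1/10$ and $\nabla\psi(\eta)\ne0$, then $s$ is at distance at least $1/5$ from the integers, and (\ref{two}) gives $p'-p=\ell\,\eta'(s)/4+O(\eps\ell)$. The sign in the definition of $g$ is then $+$ on $(0,1)$ and $(2,3)$, and $-$ on $(1,2)$ and $(3,4)$. Integrating $\pm f'$ over these four intervals proves (\ref{count}).

\medskip\noindent{\em Step 4: integration over the times.} We integrate (\ref{count}) over $(\R/\tau\mathbf Z)^m$. For fixed $s$, subdivide the domain according to the set $I=\{i:s_i\in\Gamma_1\}$ and the order of the times in each arc. On each piece the successive values of $p$ are fixed, and $p'-p=\xi_I$. In particular, the pieces with $I$ or $I^c$ empty do not contribute to $g$.

Taking Laplace transforms, we see that the integral of $\Phi_i$ over the ordered times in its arc is the Fourier transform of
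$$
\begin{pmatrix}\partial_{\tau_i}k_i&k_i\\\partial_{\tau_i}^2k_i&\partial_{\tau_i}k_i\end{pmatrix},
$$
with $k_i$ a convolution as in Step 1. For two matrices of this form, both $\tr NK_1K_2$ and $\tr K_1NK_2$ equal $(\partial_{\tau_1}+\partial_{\tau_2})k_1k_2$. So the gradient terms in $J$ cancel, and the integral of $g(s)$ over the piece is
$$
2(\partial_{\tau_1}+\partial_{\tau_2})\int|\xi_I\cdot\nabla\psi|\,(\beta*k_1)(\tau_1,\eta)\,(\beta*k_2)(\tau_2,-\eta)\,d\eta .
$$
Likewise, the integral of $A$ is the sum over all orderings of $2\partial_\tau(\beta*\beta*k)(\tau,0)$.

All these kernels are evaluated well inside the light cone. The normalizing factors $e^{\pm a\cdot\eta}$ from Step 1 cancel in the product, and $\kappa\ell\le C_\delta$. By (\ref{Sbd}), (\ref{quarter}) and Cauchy's inequalities on the scale $c/\langle\ell\rangle$, removing the mollifiers changes the two sums by at most
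$$
C^m\kappa\langle\ell\rangle^Ce^{\max(\tau_1,\tau_2)\ell/2}.
$$
This is $O(C^me^{(1-\delta/4)\ell})$ when $|\tau_i-2|\le\delta$. Without the mollifiers, the integral of $\int_0^\tau g\,ds-4A$ is exactly $2D_\Xi$. Hence (\ref{count}) proves the lemma. \hfill$\Box$

\end{document}
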